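\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\js}{\langle\sigma\rangle}
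\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Av}{Av}

\title{Energy of waves outside rotating obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let waves reflect from a rigid obstacle which rotates at a constant rate.
For an obstacle of any shape, trapping or not, the energy stays bounded if
the rotation is slow enough. All waves then scatter, and the local energy
decays logarithmically. No rate is slow enough for all shapes: for every
nonzero angular velocity there is an arbitrarily small obstacle,
diffeomorphic to a ball, outside which some wave grows exponentially.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the wave equation outside a perfectly reflecting body
which spins about a fixed axis at a constant rate. A moving reflector can do
work on a wave, and we ask whether that work can be unbounded. We will show
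that it cannot if the body is given and the rate is small, and that it can if
the rate is given and the body is suitably chosen.

Boundedness of the energy is a basic problem in the scattering theory for
moving obstacles started by Cooper and Strauss \cite{Cooper,CS76,CS82}. For
periodic motions, the positive results known to us need a hypothesis which
lets all rays escape, and the counterexamples rely on a trapped ray whose
frequency grows. Uniform rotation of a general body belongs to neither class.
Rays may be trapped, but their frequencies stay bounded.

The next three subsections set up the model and describe the results. The
fourth compares them with earlier work.

\subsection{Rotating obstacle}\label{model}
Let $d\geq 3$, let $B_\rho\subset\R^d$ be the open ball with center $0$ and
radius $\rho$, and let $S=\pa B_1$. An \emph{obstacle} $\cO$ is the closure
of a nonempty bounded open set with $C^\infty$ boundary, such that
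$\Om=\R^d\setminus\cO$ is connected. Let $\cR(\theta)$ be the rotation by the
angle $\theta$ in the $(x_1,x_2)$-plane, and put
\[
\Theta=x_1\pa_2-x_2\pa_1,\qquad L=-i\Theta .
\]
For an angular velocity $\om$ with $|\om|\max_{\cO}|x|<1$, we study
\begin{equation}\label{wave}
\Box u:=u_{tt}-\Delta u=0\ \text{ in }\cR(\om t)\Om,
\qquad u=0\ \text{ on }\cR(\om t)\pa\Om .
\end{equation}
Functions are extended by zero to the obstacle. The energy is
\[
E(t)=E[u](t)=\frac12\int\big(|u_t|^2+|\na u|^2\big)\,dx .
\]
The function $v(t,x)=u(t,\cR(\om t)x)$ solves the autonomous problem
\begin{equation}\label{rotwave}
(\pa_t-\om\Theta)^2v-\Delta v=0\ \text{ in }\Om,\qquad v=0\ \text{ on }\pa\Om .
\end{equation}
The boundary in \eqref{wave} is timelike, so the problem is well posed (see
\cite[Sect.~24.1]{Hor} or \cite{PetkovBook}). The pairs
$(v,v_t-\om\Theta v)$ evolve by a strongly continuous group $U(t)$ on the
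completion of $C_c^\infty(\Om)^2$ in the energy norm. By a solution we always
mean one of finite energy, possibly complex valued. A solution is
\emph{regular} if its data are real and belong to $C_c^\infty(\Om)^2$. It is
then smooth and has compact support at each time.

For regular solutions the energy in the rotating frame,
\begin{equation}\label{J}
J=E+\om M,\qquad M=M[u]=\int u_t\,\Theta u\,dx,
\end{equation}
is conserved (Proposition \ref{cons}). This is the wave analogue of the
Jacobi integral. For hard balls in a bounded rotating container, that
integral bounds the energy, because the angular momentum is controlled by the
energy \cite{BDGGS}. The same argument applies to light rays. The quantity
$|\xi|-\om(x_1\xi_2-x_2\xi_1)$ is constant along a reflected ray with wave
vector $\xi$. So if $\cO\subset B_1$ and $|\om|<1$, the frequency $|\xi|$
never changes by a factor greater than $(1+|\om|)/(1-|\om|)$. For waves the
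argument breaks down. A wave reaches beyond the cylinder
$\om^2(x_1^2+x_2^2)=1$, the form $M$ is not bounded by $E$, and $J$ is
indefinite.

\subsection{Slow rotation}
We will prove in Theorem \ref{bounded} that for every obstacle there exist
$\om_0>0$ and $C$ such that, for $|\om|\le\om_0$, all solutions satisfy
\[
|E(t)-E(0)|\le C|\om|\,E(0),\qquad t\in\R .
\]
Nothing is assumed about the rays, and no derivatives are lost. It follows
that every solution is asymptotic to a free wave and that the scattering
operator is an isomorphism (Corollary \ref{scatter}). The local energy decays
like $(\log t)^{-2}$ for compactly supported data with one more derivative
(Corollary \ref{decay}). This extends Burq's theorem \cite{Burq} from
obstacles at rest to slowly rotating ones.

The proof compares two exponentials. Trapping can amplify a wave of frequency
$\si$ in the rotating frame by at most $e^{C(1+|\si|)}$. The part of that
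wave which carries negative $J$ has azimuthal number at least $|\si/\om|$, so
it must tunnel through a centrifugal barrier, at the cost
$e^{-c|\si/\om|}$. The second factor wins when $\om$ is small.

\subsection{Growing waves}
The bound for rays depends only on the size of the body, and one might expect
the same of $\om_0$. This is false. We will prove in Theorem \ref{unstable}
that for every $\om\ne0$ there are arbitrarily small obstacles for which some
solution satisfies
\[
E(t)=e^{2\eps t}E(0)>0,\qquad \eps>0 .
\]
The speed of the boundary is thus as small as we please. The obstacle can be
a finite union of disjoint round balls, or a single smooth body diffeomorphic
to a ball.

The obstacle acts as a cavity with a slightly leaky wall. We arrange that one
mode of the cavity radiates mainly into an azimuthal number which carries
negative $J$. Since $J$ is conserved and is positive in the cavity, the mode
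grows as it radiates.

\subsection{Literature review}
Energy bounds and decay for moving star-shaped bodies were obtained with
multipliers in \cite{Cooper,CS76}. For non-trapping periodic motions, the
long time behavior is reduced to the location of resonances in
\cite{CS82,Vainberg,Kian}. In the general theory, boundedness of the energy
is a hypothesis; see \cite{GP,PetkovBook} and the survey \cite{PetkovSurvey}.
Popov and Rangelov \cite{PR} proved exponential growth when a trapped ray is
accelerated. As far as we know, boundedness had not been proved for a
trapping obstacle in nontrivial periodic motion, and growth had not been
proved for an obstacle in uniform rotation. Growth by parametric resonance
for time-periodic potentials is shown in \cite{CPR}. Energy bounds for the
Schr\"odinger equation with rotating potentials are given in \cite{EKS}.

Amplification of waves by a rotating absorbing body was predicted by
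Zel'dovich \cite{Zel}, and the instability of rotating stars through emission
of radiation was explained by Friedman and Schutz \cite{FS}. Growing modes on
Kerr spacetimes were constructed in \cite{SR,MosInst}, by moving a real mode
into the upper half-plane. Our growing waves rest on the same sign of the
flux, but the spacetime is flat and the body is a rigid perfect reflector.

Dafermos and Rodnianski \cite{DR} proved boundedness on slowly rotating
axisymmetric black holes from the fact that superradiant frequencies are not
trapped. We use the same division of frequencies. Our obstacles have no
symmetry, so they couple the superradiant frequencies to the trapped ones,
and we have to estimate this coupling. For the trapped frequencies we follow
the method of Lebeau and Robbiano \cite{LR} and Burq \cite{Burq}. Moschidis
\cite{MosLog} proved logarithmic decay on general stationary spacetimes,
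assuming that the energy is bounded.

\section{The rotating frame}\label{frame}

From now on $|\om|\le 1/20$, until we rescale at the end of Section
\ref{growth}. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product
and norm in $L^2$, and $\js=1+|\si|$.

\begin{proposition}\label{cons}
The quantity $J$ in \eqref{J} is constant along regular solutions.
\end{proposition}

\begin{proof}
Multiplying \eqref{rotwave} by $v_t$ gives
\[
\tfrac12\pa_t\big(v_t^2+|\na v|^2-\om^2(\Theta v)^2\big)
=\operatorname{div}(v_t\na v)+\Theta\big(\om v_t^2-\om^2v_t\Theta v\big).
\]
The right side has integral zero, because $\Theta$ is divergence free and
$v_t=0$ on $\pa\Om$. Since $v_t$ corresponds to $u_t+\om\Theta u$, the
integral of the left side is $dJ/dt$.
\end{proof}

The function $v=e^{-i\si t}w(x)$ satisfies the equation in \eqref{rotwave} if
and only if $P_\si w=0$, where
\[
P_\si=-\Delta-(\si+\om L)^2 .
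\]
We always write $\si=s+i\eps$, and we assume that either $\eps>0$, or
$\eps=0$ and $s\notin\om\Z$. Let $(Y_j)$ be an orthonormal basis of $L^2(S)$
made of spherical harmonics of degrees $l_j$, with $LY_j=m_jY_j$. Put
\[
\nu_j=l_j+d/2-1\ge\max(|m_j|,1/2),\qquad k_j=\si+\om m_j,
\]
and let $w_j(r)$ be the coefficient of $Y_j$ in $w(r\,\cdot)$. The equation
$P_\si w=0$ separates into radial Helmholtz equations with wave numbers
$k_j$. The outgoing solution of such an equation, and the associated
Dirichlet-to-Neumann symbol, are
\[
h(r)=r^{1-d/2}K_\nu(-ikr),\qquad \La(\rho)=-\rho^{d-1}h'(\rho)/h(\rho),
\]
where $K_\nu$ is the Macdonald function. We write $h_j$ and $\La_j$ when
$(\nu,k)=(\nu_j,k_j)$. If $\im k>0$ then the multiples of $h$ are the only
solutions which are square integrable at infinity, and integration by parts
gives
\begin{equation}\label{green}
\La(\rho)|h(\rho)|^2=\int_\rho^\infty
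\Big(|h'|^2+\frac{l(l+d-2)}{r^2}|h|^2-k^2|h|^2\Big)r^{d-1}dr .
\end{equation}
The following lemma is proved in Section \ref{tools}.

\begin{lemma}\label{bessel}
Let $\nu=l+d/2-1$ for an integer $l\ge0$. Suppose that $\im k\ge0$, $k\neq0$
and $1\le r\le\rho\le5$.

(i) The function $|h|$ is positive and nonincreasing. Hence
$\re\La(\rho)\ge0$.

(ii) $|\La(\rho)|+|\pa_k\La(\rho)|\le C(\nu+|k|)$, where $C$ depends only on
$d$.

(iii) If $|k|\le\nu/10$ then $|h(\rho)|\le2(r/\rho)^{\nu/2}|h(r)|$.

(iv) $\im\La(\rho)=-b\re k$ for some $b\ge(1+2\nu/|k|)^{-2\nu}$. If $k$ is
real then $\im\La(\rho)$ does not depend on $\rho$.
\end{lemma}

For $1\le\rho\le5$ and $w,\phi\in H^1(B_\rho)$ let
\begin{align*}
q^\rho_\si(w,\phi)={}&\int_{B_\rho}\Big(\na w\cdot\na\ol\phi
-\om^2\Theta w\,\Theta\ol\phi-(2\si\om Lw+\si^2w)\ol\phi\Big)dx\\
&+\sum_j\La_j(\rho)\,w_j(\rho)\ol{\phi_j(\rho)} .
\end{align*}
The trace theorem says that
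$\sum_j\nu_j|w_j(\rho)|^2\le C\|w\|_{H^1(B_\rho)}^2$. So Lemma \ref{bessel}
(ii) shows that $q_\si^\rho$ and $\pa_\si q_\si^\rho$ are bounded forms, with
norms at most $C\js^2$. In particular, $q_\si^\rho$ is norm continuous in
$\si$, and holomorphic for $\eps>0$. Since $L$ is symmetric on $B_\rho$ and
$|Lw|\le\rho|\na w|$,
\begin{align}
\re q_\si^\rho(w,w)&\ge\tfrac12\|\na w\|^2+(\eps^2-2s^2)\|w\|^2,
\label{garding}\\
\im q_\si^\rho(w,w)&=-2\eps\big((s+\om L)w,w\big)
+\sum_j\im\La_j(\rho)\,|w_j(\rho)|^2. \label{flux}
\end{align}

The \emph{outgoing extension} of $w\in H^1(B_\rho)$ is defined by
$w_j(r)=w_j(\rho)h_j(r)/h_j(\rho)$ for $r>\rho$. By Lemma \ref{bessel} (i),
$\|w\|_{L^2(B_5)}\le C\|w\|_{H^1(B_\rho)}$. The extension belongs to
$H^1(B_5)$, and
\begin{equation}\label{extend}
q_\si^{\rho'}(w,\phi)=q_\si^\rho(w,\phi),\qquad
\rho\le\rho'\le5,\quad\phi\in H^1(B_{\rho'}).
\end{equation}
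Indeed, if $w$ has finitely many nonzero coefficients then \eqref{extend} is
an integration by parts. Taking $\phi=w$ and using \eqref{garding}, we bound
the $H^1(B_5)$ norm by the $H^1(B_\rho)$ norm. The general case follows by
density.

\section{Slowly rotating obstacle of any shape}\label{slow}

In this section the obstacle is fixed. After a change of scale we may assume
that $\cO\subset B_1$. Unless stated otherwise, constants depend only on $d$
and $\cO$.

\begin{theorem}\label{bounded}
For every obstacle in $\R^d$, $d\ge3$, there exist $\om_0>0$ and $C$ such
that if $|\om|\le\om_0$ then every solution of \eqref{wave} satisfies
\[
|E(t)-E(0)|\le C|\om|\,E(0),\qquad t\in\R .
\]
\end{theorem}

\subsection{Resolvent estimate}
Let $X=\{w\in H^1(B_2):w=0\text{ on }\cO\}$. The Poincar\'e inequality
$\|w\|\le C\|\na w\|$ holds on $X$. Let $T(\si):X\to X^*$ be the operator
defined by $q^2_\si$.

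\begin{proposition}\label{resolvent}
If $|\om|$ is small enough then, for all $\si$ with $0<\im\si\le1$, the
operator $T(\si)$ is invertible and
\[
\|T(\si)^{-1}\|+\|\pa_\si T(\si)^{-1}\|\le e^{C\js}.
\]
\end{proposition}

\begin{proof}
It is enough to show that
\begin{equation}\label{goal}
N:=\|w\|_{H^1(B_2)}\le e^{C\js}\|f\|
\quad\text{whenever}\quad T(\si)w=f\in L^2(B_2).
\end{equation}
To see this, put $c_0=2s^2+1$. By \eqref{garding}, $T+c_0$ is coercive. So
$T$ is Fredholm of index zero, and \eqref{goal} makes it invertible. The
bounds then follow from the identities $T^{-1}=(I+c_0T^{-1})(T+c_0)^{-1}$ and
$\pa_\si T^{-1}=-T^{-1}(\pa_\si T)T^{-1}$.

By \eqref{garding} and the Poincar\'e inequality, there is $s_0>0$ such that
$q_\si^2$ is uniformly coercive on $X$ for $|s|\le s_0$. This gives
\eqref{goal} for such $s$. We now take $s\ge s_0$, so that $\js\le Cs$. The
case $s\le-s_0$ differs only by a change of sign in \eqref{flux}.

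\medskip\noindent\emph{Step 1}.
Replace $w$ by its outgoing extension. By \eqref{extend}, $P_\si w=f$ in
$\Om\cap B_5$, and \eqref{garding} gives
\begin{equation}\label{grad}
\|\na w\|_{L^2(B_3)}\le C\big(s\|w\|_{L^2(B_3)}+\|f\|\big).
\end{equation}
Lemma \ref{bessel} (i) implies that
$\|w\|^2_{L^2(B_4\setminus B_3)}\le C\sum_j|w_j(3)|^2$. This, \eqref{grad}
and the unique continuation estimate in Lemma \ref{ucp} below yield
\[
N^2\le e^{C_1s}\Big(\|f\|^2+\sum_j|w_j(3)|^2\Big).
\]
Let $A\ge20(1+1/s_0)$. If $\nu_j\ge As$ then $|k_j|\le\nu_j/10$, so Lemma
\ref{bessel} (iii) gives
\begin{equation}\label{tunnel}
|w_j(3)|^2\le4(2/3)^{\nu_j}|w_j(2)|^2 .
\end{equation}
The sum of these terms is at most $C(2/3)^{As}N^2$. We fix $A$, independently
of $\om$, so large that $Ce^{C_1s}(2/3)^{As}\le1/2$ for all $s\ge s_0$. Then
\begin{equation}\label{lowmodes}
N^2\le2e^{C_1s}\Big(\|f\|^2+\sum_{\nu_j<As}|w_j(3)|^2\Big).
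\end{equation}

\medskip\noindent\emph{Step 2}.
Assume that $|\om|\le1/(2A)$. We have $q^3_\si(w,w)=(f,w)$. By \eqref{flux}
and Lemma \ref{bessel} (iv),
\[
2\eps\big((s+\om L)w,w\big)_{L^2(B_3)}
+\sum_jb_j(s+\om m_j)|w_j(3)|^2\le\|f\|N .
\]
By \eqref{grad}, the first term is at least
$2\eps\big((1-C|\om|)s\|w\|^2-C\|f\|\|w\|\big)$, with norms over $B_3$. For
small $|\om|$ this is at least $-C\|f\|N$.

A term of the sum can be negative only if $\nu_j>s/|\om|$. For such $j$,
\eqref{tunnel} holds and $|\La_j(3)|\le C\nu_j$. Since $\log(3/2)>1/3$, the
negative terms add up to at least $-Ce^{-s/(3|\om|)}N^2$. There are none if
$\om=0$.

If $\nu_j<As$ then $s+\om m_j\ge s/2$, so $b_j\ge(1+4A)^{-2As}$. We conclude
that
\[
\sum_{\nu_j<As}|w_j(3)|^2\le e^{Cs}\big(\|f\|N+e^{-s/(3|\om|)}N^2\big).
\]
Substitute this in \eqref{lowmodes}. If $|\om|$ is small enough, the
coefficient of $N^2$ on the right is at most $1/2$ for all $s\ge s_0$, and
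\eqref{goal} follows.
\end{proof}

\subsection{Energy bound}
Fix a real radial function $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$.
We will use the local energy estimate for a free wave $u_0$ in $\R^d$,
$d\ge3$ (see \cite[Lemma 2.2]{SS}):
\begin{equation}\label{free}
\int_\R\big(\|u_0(t)\|^2_{H^1(B_2)}+\|\pa_tu_0(t)\|^2_{L^2(B_2)}\big)dt
\le CE[u_0].
\end{equation}
For a function $g$ of time we write
\[
\wh g(\si)=\int_0^\infty e^{i\si t}g(t)\,dt,\qquad
\Av_\eps g=2\eps\int_0^\infty e^{-2\eps t}g(t)\,dt .
\]

\begin{proof}[Proof of Theorem \ref{bounded}]
In the first three steps $u$ is a regular solution.

\medskip\noindent\emph{Step 1}.
The function $\wt u=(1-\chi)u$ solves $\Box\wt u=G:=[\Delta,\chi]u$ in all of
$\R^d$. The source $G$ is supported in $B_2$, and the Poincar\'e inequality
gives
\[
E[\wt u](t)+\|G(t)\|^2+\big|M[u](t)-M[\wt u](t)\big|\le CE(t).
\]
Hence, by Proposition \ref{cons},
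\begin{equation}\label{transfer}
|E(t)-E(0)|\le C|\om|\big(E(t)+E(0)\big)
+|\om|\,\big|M[\wt u](t)-M[\wt u](0)\big| .
\end{equation}
We have $\frac d{dt}M[\wt u]=\int G\,\Theta\wt u\,dx=O(E(t))$. So Gronwall's
inequality shows that $E(t)\le Ce^{C|\om|t}E(0)$ for $t\ge0$ and small
$|\om|$. Let $\gamma$ be the infimum of the numbers $\gamma'>0$ such that
$e^{-\gamma't}\|U(t)\|$ is bounded for $t\geq0$. We may assume that
$\gamma<1$. From now on $\gamma<\eps\le1$, so that $\Av_\eps E<\infty$. No
constant will depend on $\eps$.

\medskip\noindent\emph{Step 2}.
Let $u_0$ be the free wave with the same data as $u$, and let
$v_0(t,x)=u_0(t,\cR(\om t)x)$. Put $v_1=v-(1-\chi)v_0$. The function
$\wh v_1(\si)$ belongs to $H^1(\R^d)$, vanishes on $\cO$, and solves
$P_\si\wh v_1=f(\si)$ in $\Om$, where
\[
f(\si)=-[\Delta,\chi]\wh v_0(\si)+\chi u_t(0)-i(\si+\om L)\big(\chi u(0)\big).
\]
Since $f(\si)$ is supported in $B_2$ and $\wh v_1$ is square integrable,
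$\wh v_1$ is the outgoing extension of its restriction to $B_2$. By
\eqref{extend},
\begin{equation}\label{laplace}
\wh v(\si)=(1-\chi)\wh v_0(\si)+T(\si)^{-1}f(\si)\qquad\text{in }B_2 .
\end{equation}
Proposition \ref{resolvent}, \eqref{free} and Plancherel's theorem now give a
constant $C_2$ such that
\begin{equation}\label{integrated}
\int_\R e^{-C_2|s|}\,\|\wh v(s+i\eps)\|^2_{H^1(B_2)}\,ds\le CE(0).
\end{equation}

\medskip\noindent\emph{Step 3}.
We will show that
\begin{equation}\label{torque}
\Av_\eps\big|M[\wt u](\cdot)-M[\wt u](0)\big|\le C\big(\Av_\eps E+E(0)\big).
\end{equation}
Let $\cF$ be the unitary Fourier transform in $x$, which commutes with $L$.
Put
\[
a(t)=e^{i|\xi|t}\big(\cF\wt u_t-i|\xi|\cF\wt u\big),\qquad
y(t)=a(t)-a(0)=\int_0^te^{i|\xi|\tau}\cF G(\tau)\,d\tau .
\]
Since $\wt u$ is real, $2E[\wt u]=\|a\|^2$ and
$2M[\wt u]=-(|\xi|^{-1}La,a)$. The operator $|\xi|^{-1}L$ is symmetric, so
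\begin{align*}
2\big|M[\wt u](t)-M[\wt u](0)\big|
&\le\big|\big(|\xi|^{-1}Ly(t),a(t)+a(0)\big)\big|\\
&\le\big\||\xi|^{-1}Ly(t)\big\|^2+C\big(E(t)+E(0)\big).
\end{align*}
Let a subscript $m$ denote the projection on the eigenspace $L=m$. For
$\eta\in(0,1)$, to be chosen below,
\begin{equation}\label{split}
\big\||\xi|^{-1}Ly\big\|^2\le\eta^{-2}\|y\|^2
+\sum_{m\ne0}m^2\int_{|\xi|<\eta|m|}|y_m(t,\xi)|^2\,\frac{d\xi}{|\xi|^2}.
\end{equation}
We have $\|y(t)\|^2\le C(E(t)+E(0))$, so only the sum needs attention.

Fix $m\ne0$ and $\xi$ with $|\xi|<\eta|m|$. Let
$g(t)=\cF\big(([\Delta,\chi]v(t))_m\big)(\xi)$ and $\la=|\xi|-\om m$. Then
$y_m(t,\xi)=\int_0^te^{i\la\tau}g(\tau)\,d\tau$, and Plancherel's theorem
gives
\begin{equation}\label{poisson}
\Av_\eps|y_m(\cdot,\xi)|^2
=\frac1\pi\int_\R\frac{\eps}{(s-\la)^2+\eps^2}\,|\wh g(s+i\eps)|^2\,ds .
\end{equation}
A function on $B_2$ with $L=m$ is orthogonal to all polynomials of degree
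less than $|m|$. On $B_2$, the function $e^{-ix\cdot\xi}$ differs from such a
polynomial by at most $(2|\xi|)^{|m|}/|m|!\le(2e\eta)^{|m|}$. Therefore
\[
|g(t)|\le C(2e\eta)^{|m|}E(t)^{1/2},\qquad
|\wh g(\si)|\le C(2e\eta)^{|m|}\|\wh v(\si)\|_{H^1(B_2)} .
\]
The part of \eqref{poisson} where $|s-\la|\ge1$ is at most
$\Av_\eps|g|^2\le C(2e\eta)^{2|m|}\Av_\eps E$. In the other part,
$|s|\le1+2\eta|m|$, provided that $|\om|\le\eta$. There we integrate first in
$\xi$, using
\[
\int_{|\xi|<\eta|m|}\frac{\eps}{(s+\om m-|\xi|)^2+\eps^2}\,
\frac{d\xi}{|\xi|^2}\le C|m|^{d-3},
\]
and then in $s$, using \eqref{integrated}. Thus the average of the sum in
\eqref{split} is at most
\[
C\sum_{m\ne0}|m|^d(2e\eta)^{2|m|}\big(\Av_\eps E+e^{2C_2\eta|m|}E(0)\big).
\]
We fix $\eta$ so that $2e\eta\,e^{C_2\eta}<1$. The series then converges, and
\eqref{torque} is proved.

\medskip\noindent\emph{Step 4}.
By \eqref{transfer} and \eqref{torque},
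$|\Av_\eps E-E(0)|\le C|\om|(\Av_\eps E+E(0))$. Hence, for small $|\om|$,
\begin{equation}\label{abel}
|\Av_\eps E-E(0)|\le C_3|\om|E(0),\qquad\gamma<\eps\le1 .
\end{equation}
This extends to all solutions by density and by taking real and imaginary
parts.

Datko's theorem \cite{Datko} says that a strongly continuous semigroup on a
Hilbert space decays exponentially in norm if all of its orbits are square
integrable. If $\gamma>0$, letting $\eps\downarrow\gamma$ in \eqref{abel}
shows that this applies to $e^{-\gamma t}U(t)$, contrary to the definition of
$\gamma$. So $\gamma=0$.

For $t\ge0$ we apply \eqref{abel} to $v(t+\cdot)$ and to $v$, and obtain
\[
(1-C_3|\om|)E(t)\le\Av_\eps E(t+\cdot)\le e^{2\eps t}\Av_\eps E
\le e^{2\eps t}(1+C_3|\om|)E(0).
\]
Letting $\eps\to0$ gives $E(t)\le(1+C|\om|)E(0)$. Reversal of time replaces
$\om$ by $-\om$, and \eqref{rotwave} is autonomous. So
$E(t)\le(1+C|\om|)E(t')$ for all real $t$ and $t'$, which proves the theorem.
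\end{proof}

\subsection{Scattering and local decay}
In this subsection $|\om|\le\om_0$, with $\om_0$ from the preceding proof.
Fix a real Schwartz function $\kappa$ on $\R$ with integral $1$, whose
Fourier transform is supported in $[-1,1]$. Put
$\kappa_\la(t)=\la\kappa(\la t)$ for $\la\ge1$, and let $1_+$ be the
indicator function of $\{t>0\}$.

\begin{corollary}\label{scatter}
For every solution $u$ of \eqref{wave} there are free waves $u_\pm$ such that
$E[u-u_\pm](t)\to0$ as $t\to\pm\infty$. The maps $u\mapsto u_\pm$ are
isomorphisms onto the space of free waves of finite energy. In particular,
the scattering operator $u_-\mapsto u_+$ is an isomorphism, and
$|E[u_+]-E[u_-]|\le C|\om|E[u_-]$.
\end{corollary}

\begin{proof}
It is enough to consider real solutions and $t\to+\infty$. By
\eqref{integrated}, which extends to all solutions by density, the functions
$\kappa_\la*(e^{-\eps t}1_+v)$ stay bounded in $L^2(\R;H^1(B_2))$ as
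$\eps\to0$. By Theorem \ref{bounded} they converge pointwise in $t$. Fatou's
lemma and reversal of time show that $\kappa_\la*v\in L^2(\R;H^1(B_2))$. The
same holds for all time derivatives of $\kappa_\la*v$.

The functions $\kappa_\la*v$ solve \eqref{rotwave} and converge to $v$ in
energy as $\la\to\infty$. By Theorem \ref{bounded}, it suffices to construct
$u_+$ for solutions of this form. For them $E[\chi u](t)\to0$ and
$G\in L^2(\R\times B_2)$. The dual of \eqref{free} gives
\[
\Big\|\int_Ie^{i|\xi|t}\cF G(t)\,dt\Big\|\le C\|G\|_{L^2(I\times B_2)}
\]
for every interval $I$. So the amplitude $a(t)$ defined in Step 3 converges
in $L^2$, and its limit determines $u_+$.

We have $E[u_+]=\lim_{t\to\infty} E(t)$. Hence $u\mapsto u_+$ is bounded
above and below, and it remains to check that its range is dense. Let $u_+$
be a free wave whose data have Fourier transforms in
$C_c^\infty(\R^d\setminus\{0\})$. On $B_2$ it decays rapidly, with all
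derivatives. The function $(1-\chi)u_+$ vanishes near the obstacle, and
$\Box((1-\chi)u_+)=[\Delta,\chi]u_+\in L^1(\R;L^2)$. Let $Z(t)$ be its Cauchy
data in the rotating frame. By Duhamel's formula and Theorem \ref{bounded},
$U(-t)Z(t)$ converges as $t\to\infty$. The solution which has this limit as
its data is asymptotic to $u_+$.
\end{proof}

\begin{corollary}\label{decay}
Suppose that the data of $u$ are supported in $B_R$ and belong to the domain
of the generator of $U$. Let $\cE$ be the square of their graph norm. Then
\[
\int_{B_R}\big(|u_t|^2+|\na u|^2\big)dx\le\frac{C_R\,\cE}{(\log(2+t))^2},
\qquad t\ge0 .
\]
\end{corollary}

\begin{proof}
We assume that $R\geq2$ and $\cE=1$, and we let constants depend on $R$. A
free wave with data supported in $B_R$ satisfies
\begin{equation}\label{huygens}
\|u_0(t)\|_{H^1(B_R)}+\|\pa_tu_0(t)\|_{L^2(B_R)}\le C(1+t)^{-3}E[u_0]^{1/2}.
\end{equation}
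This is Huygens' principle for odd $d$. For even $d\ge4$ it follows from the
Poisson formula, whose kernel is $O(t^{1-d})$.

Let $V=(v,v_t)$, with values in $H^1(B_2)\times L^2(B_2)$. By Theorem
\ref{bounded} applied to $v$ and $v_t$, the functions $V$ and $V'$ are
bounded on $\R$. Formula \eqref{laplace} holds for $v$ by density. Together
with \eqref{huygens} and Proposition \ref{resolvent}, it shows that
$\wh V=(\wh v,-i\si\wh v-v(0))$ and $\pa_\si\wh V$ are bounded by $e^{C\js}$
for $0<\eps\le1$. We write $\kappa_\la*(e^{-\eps t}1_+V)$ as a Fourier
integral over $|s|\le\la$, integrate by parts once, and let $\eps\to0$. The
result is
\[
\|\kappa_\la*(1_+V)(t)\|\le e^{C\la}/t .
\]
The bounds on $V$ and $V'$ give $\|V(t)-\kappa_\la*(1_+V)(t)\|\le C/\la$ for
$t\ge1$. Taking $\la$ to be a small multiple of $\log t$, we find that
$\|V(t)\|\le C/\log(2+t)$. The same bound follows for $\|G(t)\|$. Duhamel's
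formula for $\Box\wt u=G$ and \eqref{huygens} extend the estimate from $B_2$
to $B_R$.
\end{proof}

\section{Rotating obstacle with a growing wave}\label{growth}

\begin{theorem}\label{unstable}
Let $d\ge3$, $\om\ne0$ and $0<R<1/|\om|$. There exist an obstacle
$\cO\subset B_R$, a number $\eps>0$ and a nonzero solution of \eqref{wave}
such that $E(t)=e^{2\eps t}E(0)$ for all $t$. The obstacle can be chosen to
be

(i) a finite union of disjoint closed balls, or

(ii) diffeomorphic to a closed ball.
\end{theorem}

We will first find a growing mode for a nonnegative potential, and then
replace the potential by an obstacle. Until the last step, $0<\om\le1/20$ is
fixed, and constants may depend on it.

\subsection{Cavity with a leaky wall}
We will call a function \emph{even} if it is even in each of the variables
$x_3,\dots,x_{d-1}$. This is no restriction if $d=3$. The second Dirichlet
eigenvalue $\mu_2$ of $-\Delta$ in $B_1$ has eigenspace spanned by
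$x_if(|x|)$, $1\le i\le d$, where $f>0$ on $[0,1)$. Put $\psi_0=x_df(|x|)$.

For real $s$, the operator $P_s$ in $B_1$ with the Dirichlet condition is
self-adjoint with compact resolvent. Its eigenvalues have the form
$\mu'-(s+\om m)^2$, where $\mu'$ is a Dirichlet eigenvalue of $-\Delta$ and
$m\in\Z$. By avoiding a countable set, we can fix $s>\sqrt{\mu_2}$ such that
$s\notin\om\Z$ and
\[
\la_0:=\mu_2-s^2<0
\]
is not of this form for any $m\ne0$. Then $\la_0$ is a simple eigenvalue of
$P_s$ on even functions, with eigenfunction $\psi_0$.

For a distribution $g=\sum_jg_jY_j$ on $S$ let
\[
Q(g)=\sum_j\im\La_j(1)\,|g_j|^2,
\]
where the $\La_j$ are taken at $\si=s$. For large $\nu_j$ we have
$|k_j|\le\nu_j/10$. Since $k_j$ is real, the Wronskian
$\im\La_j(\rho)\,|h_j(\rho)|^2=-\rho^{d-1}\im(h_j'\ol h_j)(\rho)$ is constant
in $\rho$. Comparing $\rho=1$ with $\rho=2$ and using Lemma \ref{bessel} (ii)
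and (iii), we get $|\im\La_j(1)|\le C\nu_j2^{-\nu_j}$. So $Q$ is continuous
on $H^{-d}(S)$. This space contains all finite measures.

\begin{lemma}\label{cavity}
There exist smooth even functions $V>0$ on $\ol B_1$ and $\beta>0$ on $S$
with the following property. Zero is a simple Dirichlet eigenvalue of $P_s+V$
on even functions in $B_1$, and the normalized eigenfunction $\psi$ satisfies
\[
\big((s+\om L)\psi,\psi\big)>0,\qquad Q(\beta\,\pa_r\psi)>0 .
\]
\end{lemma}

\begin{proof}
Let $\theta$ be the polar angle in the $(x_1,x_2)$-plane. Let
$\Gamma\subset S$ be the unit circle in that plane, and let $\ell$ be arc
length measure on $\Gamma$. Fix an integer $n>s/\om$. The expansion of
$e^{-in\theta}\ell$ contains only terms with $m_j=-n$, and for them
$k_j=s-\om n<0$. By Lemma \ref{bessel} (iv),
\begin{equation}\label{ring}
Q(e^{-in\theta}\ell)>0 .
\end{equation}
Note that $\pa_r\psi_0=0$ on $\Gamma$. We will perturb $\psi_0$ by a real
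potential so that its radial derivative on $\Gamma$ becomes, to first order,
a multiple of $e^{-in\theta}$.

Fix $p\in(d,\infty)$, and let $\cG$ be the space of real even functions in
$L^p(B_1)$ which do not depend on $\theta$. For $g\in\cG$ let $\psi_\pm[g]$
be the solution of
\[
(P_s-\la_0)\psi=g\,e^{\pm in\theta},\qquad L\psi=\pm n\psi,\qquad\psi|_S=0 .
\]
It exists and is unique by the choice of $s$. On $\Gamma$ we have
$\pa_r\psi_\pm[g]=\alpha_\pm(g)e^{\pm in\theta}$ for some numbers
$\alpha_\pm(g)$. The functionals $\alpha_\pm$ are continuous on $\cG$, since
$W^{2,p}(B_1)\subset C^1(\ol B_1)$. The example
$\psi_-=(x_1-ix_2)^n(1-|x|^2)$ shows that $\alpha_-\ne0$. By density, we can
fix a smooth $g\in\cG$ with $\alpha_-(g)\ne0$ and with compact support in
\[
\{x\in B_1:\ x_d\ne0,\ (x_1,x_2)\ne(0,0)\}.
\]
We have $(P_s-\la_0)(ge^{\pm in\theta})=g_\pm e^{\pm in\theta}$, where
\[
g_\pm=\Big(-\Delta+\frac{n^2}{x_1^2+x_2^2}-(s\pm\om n)^2-\la_0\Big)g\in\cG .
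\]
Since $g$ vanishes near $S$, $\alpha_+(g_+)=\alpha_-(g_-)=0$. But
$g_+=g_--4s\om n\,g$, so
\[
\alpha:=\alpha_-(g_+)=-4s\om n\,\alpha_-(g)\ne0 .
\]

Let $W=-2g_+\cos(n\theta)/\psi_0$. This function is real, even and smooth,
because $\psi_0$ does not vanish on the support of $g$. Also
$(W\psi_0,\psi_0)=0$. For small real $\tau$, analytic perturbation theory
gives a simple eigenvalue $\la_\tau=\la_0+O(\tau^2)$ of $P_s+\tau W$ on even
functions, with eigenfunction
\[
\psi_\tau=\psi_0+\tau\big(\psi_+[g_+]+\psi_-[g_+]\big)+O(\tau^2).
\]
By elliptic regularity, $\psi_\tau$ is smooth and the expansion holds in
$C^1(\ol B_1)$. Thus $\tau^{-1}\pa_r\psi_\tau\to\alpha e^{-in\theta}$
uniformly on $\Gamma$. In view of \eqref{ring}, we can fix a small $\tau>0$
such that
\[
Q\big((\pa_r\psi_\tau)\ell\big)>0,\qquad
\big((s+\om L)\psi_\tau,\psi_\tau\big)>0,\qquad V:=\tau W-\la_\tau>0 .
\]
Let $\psi=\psi_\tau/\|\psi_\tau\|$. Running the heat equation on $S$ from
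$\ell$ for a short time gives smooth, positive, even functions $\beta$ which
approximate $\ell$ in $H^{-d}(S)$. By continuity, $Q(\beta\pa_r\psi)>0$ for
one of them.
\end{proof}

\begin{lemma}\label{mode}
There exist a measure $\mu$, a number $\si_*$ with $\im\si_*>0$, and a
nonzero $w\in H^1(B_2)$ such that
\begin{equation}\label{relaxed}
q^2_{\si_*}(w,\phi)+\int w\ol\phi\,d\mu=0,\qquad\phi\in H^1(B_2).
\end{equation}
The measure $\mu$ is the sum of a smooth positive volume density on
$\ol B_1$ and a smooth positive surface density on $S$.
\end{lemma}

\begin{proof}
For $\eps\ge0$ and $\delta>0$, let $H(\eps,\delta)$ be the operator on the
even functions in $L^2(B_1)$ which is associated with the form
\[
q^1_{s+i\eps}(w,\phi)+(Vw,\phi)+\frac1\delta\int_S\beta^{-1}w\ol\phi
\]
on the even functions in $H^1(B_1)$. To define $H(\eps,0)$, omit the last
term and use $H^1_0(B_1)$.

The operator $(H(\eps,\delta)+2s^2+1)^{-1}$ is compact and depends
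continuously in norm on $(\eps,\delta)\in[0,1]^2$. To see this, let
$(\eps_n,\delta_n)\to(\eps,\delta)$ and $f_n\rightharpoonup f$ in $L^2$. By
\eqref{garding}, the corresponding solutions $w_n$ are bounded in $H^1$, and
$\|w_n\|^2_{L^2(S)}\le C\delta_n$. So every weak limit point solves the limit
problem, and $w_n$ converges in $L^2$ by Rellich's theorem. This implies
convergence in norm.

It follows that the simple eigenvalue $0$ of $H(0,0)$ extends to a continuous
eigenvalue $\la(\eps,\delta)$ on a square $[0,\eps_0]^2$, with
$|\la|<\min V$. By the same compactness argument, normalized eigenfunctions
$w=w_{\eps,\delta}$ with suitable phases converge to $\psi$ weakly in $H^1$
as $(\eps,\delta)\to0$. By \eqref{flux},
\begin{equation}\label{imla}
\im\la(\eps,\delta)=-2\eps\big((s+\om L)w,w\big)
+\sum_j\im\La_j(1)\,|w_j(1)|^2 .
\end{equation}

If $\delta=0$ then the sum vanishes. By Lemma \ref{cavity}, we may decrease
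$\eps_0$ so that $\im\la(\eps_0,0)<0$. Then $\im\la(\eps_0,\delta)<0$ for all
small $\delta$.

Now take $\eps=0$ and let $\delta\to0$. For every even $\phi\in H^1(B_1)$,
\begin{align*}
\frac1\delta\int_S\beta^{-1}w\ol\phi
&=-q^1_s(w,\phi)-\big((V-\la)w,\phi\big)\\
&\longrightarrow-q_s^1(\psi,\phi)-(V\psi,\phi)=-\int_S\pa_r\psi\,\ol\phi .
\end{align*}
The last equality is Green's formula; recall that $\Theta$ is tangent to $S$.
So $\delta^{-1}w|_S\to-\beta\pa_r\psi$ weakly in $H^{-1/2}(S)$, and hence
strongly in $H^{-d}(S)$. By \eqref{imla},
\[
\delta^{-2}\im\la(0,\delta)=Q(\delta^{-1}w|_S)\longrightarrow
Q(\beta\pa_r\psi)>0 .
\]

Fix a small $\delta>0$ such that
$\im\la(\eps_0,\delta)<0<\im\la(0,\delta)$. There is $\eps\in(0,\eps_0)$ for
which $\la=\la(\eps,\delta)$ is real. Put $\si_*=s+i\eps$, and let $\mu$ have
the densities $V-\la$ on $B_1$ and $(\delta\beta)^{-1}$ on $S$. By
\eqref{extend}, the outgoing extension of $w_{\eps,\delta}$ satisfies
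\eqref{relaxed} for even $\phi$. The form is invariant under the reflections
of $x_3,\dots,x_{d-1}$, so \eqref{relaxed} holds for all $\phi$.
\end{proof}

\subsection{From potentials to obstacles}
We will say that a form is \emph{degenerate} on a space $Y$ if some nonzero
$w\in Y$ makes it vanish for all $\phi\in Y$. Let
\[
a(w,\phi)=\int_{B_2}\big(\na w\cdot\na\ol\phi
-\om^2\Theta w\,\Theta\ol\phi\big)dx .
\]

\begin{lemma}\label{persist}
Let $\mu$ be zero or the measure in Lemma \ref{mode}. Let
$X_n\subset X_\infty$ be closed subspaces of $H^1(B_2)$. Suppose that for
every $\phi\in X_\infty$ there are $\phi_n\in X_n$ such that
$\phi_n\rightharpoonup\phi$ in $H^1(B_2)$, the traces converge in
$H^{1/2}(\pa B_2)$, and
\begin{equation}\label{recovery}
a(w_n,\phi_n)\to a(w,\phi)+\int w\ol\phi\,d\mu
\end{equation}
whenever $w_n\in X_n$ and $w_n\rightharpoonup w$, also along subsequences.
Suppose that the form in \eqref{relaxed} is degenerate on $X_\infty$ for some
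$\si_*$ with $\im\si_*>0$. Then, for all large $n$, there is $\si_n$ with
$\im\si_n>0$ such that $q^2_{\si_n}$ is degenerate on $X_n$.
\end{lemma}

\begin{proof}
Let $c=|\si_*|+1$, $c_0=2c^2+1$ and $\Sigma=\{|\re\si|<c,\ \im\si>0\}$. For
$\si\in\Sigma$ and $f\in L^2(B_2)$, let $R_n(\si)f$ be the solution
$w\in X_n$ of
\[
q^2_\si(w,\phi)+c_0(w,\phi)=(f,\phi),\qquad\phi\in X_n .
\]
Define $R(\si)$ in the same way on $X_\infty$, adding $\int w\ol\phi\,d\mu$
to the left side. By \eqref{garding}, these are holomorphic families of
compact operators on $L^2(B_2)$, with norms at most $1$. Degeneracy of the
forms in the statement is equivalent to noninvertibility of $I-c_0R_n(\si)$
and $I-c_0R(\si)$.

If $f_n\rightharpoonup f$ then $w_n=R_n(\si)f_n$ is bounded in $H^1$. We test
its equation with $\phi_n$. The lower order terms and the boundary term pass
to the limit, because $\phi_n$ converges strongly in $L^2(B_2)$ and in
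$H^{1/2}(\pa B_2)$. By \eqref{recovery}, every weak limit point of $w_n$
equals $R(\si)f$. Hence $R_n(\si)\to R(\si)$ in norm. By Cauchy's estimates,
the convergence is locally uniform in $\Sigma$.

By \eqref{garding}, $I-c_0R(i)$ is invertible. The analytic Fredholm theorem
gives a closed disc $D\subset\Sigma$ with center $\si_*$ such that $I-c_0R$
is invertible on $\pa D$. The operators $(I-c_0R_n)^{-1}$ are then uniformly
bounded on $\pa D$ for large $n$. If they existed in all of $D$ for
infinitely many $n$, the maximum principle would bound them at $\si_*$, and
$I-c_0R(\si_*)$ would be injective. This is a contradiction.
\end{proof}

We will use the following theorem of Dal Maso and Malusa \cite{DM}, which
extends the construction of Cioranescu and Murat \cite{CM}. Let $A$ be a
uniformly elliptic operator in divergence form with bounded real symmetric
coefficients in a bounded open set $D$. Let $\mu$ be a nonnegative Radon
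measure which vanishes on sets of capacity zero. Divide $\R^d$ into cubes of
side $1/n$. For each cube $I\Subset D$ with $\mu(I)>0$, take the concentric
closed ball whose $A$-capacity, relative to the ball inscribed in $I$, is
$\mu(I)$. Let $\cO_n$ be the union of these disjoint balls. Then for every
$g\in H^{-1}(D)$, the solutions $\phi_n\in H^1_0(D\setminus\cO_n)$ of
$A\phi_n=g$ converge weakly in $H^1_0(D)$ to the solution of
$A\phi+\mu\phi=g$.

\begin{proof}[Proof of Theorem \ref{unstable}]
\emph{Step 1}.
Take $D=B_2$, $A=-\Delta+\om^2\Theta^2$ and $\mu$ from Lemma \ref{mode}. For
large $n$, $\cO_n\subset B_{5/4}$. Let $X_\infty=H^1(B_2)$, and let $X_n$
consist of the functions which vanish on $\cO_n$. We will check the
hypothesis of Lemma \ref{persist}.

A fixed cutoff splits each function into a part in $H^1_0(B_2)$ and a part
which vanishes on $B_{3/2}$. If $\phi$ is of the second kind, we take
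$\phi_n=\phi$. If $\phi\in H^1_0(B_2)$, we put $g=A\phi+\mu\phi$, which is in
$H^{-1}(B_2)$ by the trace theorem, and we take $\phi_n$ from the theorem
just quoted. For $w_n\in X_n\cap H^1_0(B_2)$ we then have
\[
a(w_n,\phi_n)=a(w_n,\phi)+\int w_n\ol\phi\,d\mu,
\]
which implies \eqref{recovery}. The difference $\phi_n-\phi$ is annihilated
by $A$ in $B_2\setminus\ol B_{5/4}$, vanishes on $\pa B_2$, and tends to zero
in $L^2$. By Caccioppoli's inequality it tends to zero in
$H^1(B_2\setminus\ol B_{3/2})$. This gives \eqref{recovery} for $w_n$
vanishing on $B_{3/2}$, and therefore for all $w_n$.

Lemmas \ref{mode} and \ref{persist} now give a finite union
$\cO\subset B_{5/4}$ of disjoint closed balls, and $\si$ with $\im\si>0$,
such that $q^2_\si$ is degenerate on the space of functions vanishing on
$\cO$.

\medskip\noindent\emph{Step 2}.
For part (ii), join these balls into a tree by disjoint smooth arcs in
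$B_{5/4}$, which meet the balls transversally and only at their endpoints.
The union of the balls and arcs is the intersection of a decreasing sequence
of smooth regular neighborhoods $\cO_n'\subset B_{5/4}$. Each of them is
diffeomorphic to a closed ball and has connected complement. Let $X_\infty$
and $X_n$ be the spaces of functions vanishing on $\cO$ and on $\cO_n'$. An
arc has capacity zero when $d\ge3$, so the increasing union of the $X_n$ is
dense in $X_\infty$. Thus Lemma \ref{persist} applies, with $\mu=0$ and with
$\phi_n$ the orthogonal projection of $\phi$ on $X_n$. So the conclusion of
Step 1 also holds for the obstacle $\cO_n'$, if $n$ is large.

\medskip\noindent\emph{Step 3}.
In either case we have an obstacle $\cO\subset B_{5/4}$, a number $\si$ with
$\eps=\im\si>0$, and a nonzero $w$ vanishing on $\cO$ whose outgoing
extension solves $P_\si w=0$ in $\Om\cap B_5$. The operator is elliptic
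there, so $w$ is smooth up to $\pa\Om$ and near $\pa B_2$. The formula for
the outgoing extension makes sense for all $r>2$. Multiplying \eqref{green}
by $\ol k_j$, taking imaginary parts and summing over $j$, we obtain
\begin{align*}
\eps\int_{|x|>2}\big(|\na w|^2+|(\si+\om L)w|^2\big)dx
&=-\sum_j\im\big(\ol k_j\La_j(2)\big)|w_j(2)|^2\\
&\le C\sum_j\nu_j^2|w_j(2)|^2<\infty .
\end{align*}
Also $w\in L^2(\R^d)$, because $|k_j|\ge\eps$. Hence $v=e^{-i\si t}w$ is a
solution of \eqref{rotwave} with finite energy, and $E(t)=e^{2\eps t}E(0)$.

Finally, let $\om$ and $R$ be as in the theorem. After a reflection we may
assume that $\om>0$. Let $\rho=\min(R/2,1/(20\om))$, and construct $\cO$ and
$u$ as above for the angular velocity $\rho\om$. Then $u(t/\rho,x/\rho)$
solves \eqref{wave} for the obstacle $\rho\cO\subset B_R$ and the angular
velocity $\om$.
\end{proof}

\section{Outgoing solutions and unique continuation}\label{tools}

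This section contains the two estimates whose proofs were postponed.

\subsection{Outgoing solutions}
We will use Macdonald's integral for a product of two Bessel functions
\cite[Sect.~13.71]{Watson}. It was applied to Hankel functions of complex
argument in a similar way by Chen and Liu \cite{CL}. For $\re z>0$, $r>0$ and
real $\nu$, it gives, after a change of variable,
\begin{equation}\label{macdonald}
2|K_\nu(rz)|^2=\int_0^\infty
\exp\Big(-\frac{r^2t}2-\frac{\re(z^2)}t\Big)
K_\nu\Big(\frac{|z|^2}t\Big)\frac{dt}t .
\end{equation}

\begin{proof}[Proof of Lemma \ref{bessel}]
Put $z=-ik$. For positive arguments, $K_\nu$ is positive and increasing in
$|\nu|$. So \eqref{macdonald} shows that $|K_\nu(rz)|$ is nonincreasing in
$r$ and nondecreasing in $|\nu|$. By continuity this is also true when
$\re z=0$. Recall that
\begin{equation}\label{half}
r|K_{1/2}(rz)|^2=\frac{\pi}{2|z|}\,e^{-2r\re z}.
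\end{equation}
Part (i) follows, since $\nu\ge1/2$.

(ii) Let $p(z)=-zK_\nu'(z)/K_\nu(z)=\nu+zK_{\nu-1}(z)/K_\nu(z)$. Since
$|\nu-1|\le\nu$, we have $|p-\nu|\le|z|$. Bessel's equation reads
$zp'=p^2-\nu^2-z^2$, so $|p'|\le2\nu+2|z|$. It remains to note that
$\La(\rho)=\rho^{d-2}(d/2-1+p(\rho z))$.

(iii) The function $\Phi(\tau)=K_\nu(ze^\tau)$ has no zeros and satisfies
$\Phi''=(\nu^2-k^2e^{2\tau})\Phi$. Hence, for $e^\tau\le5$,
\[
|\Phi|''\ge\re(\nu^2-k^2e^{2\tau})\,|\Phi|\ge\tfrac14\nu^2|\Phi| .
\]
Since $|\Phi|'\le0$, comparison gives
$|\Phi(\tau)|\ge|\Phi(\tau')|\cosh(\nu(\tau'-\tau)/2)$ for
$\tau\le\tau'\le\log5$. This implies (iii).

(iv) Suppose that $\eps=\im k>0$. By \eqref{green}, $\im\La(\rho)=-b\re k$,
where
\[
b=\frac{2\eps\rho^{d-2}}{|K_\nu(\rho z)|^2}\int_\rho^\infty r|K_\nu(rz)|^2dr
\ge\rho^{d-1}\frac{|K_{1/2}(\rho z)|^2}{|K_\nu(\rho z)|^2}.
\]
The inequality follows from \eqref{half} and monotonicity in $\nu$. The
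recurrence $K_{\alpha+1}(\zeta)=K_{\alpha-1}(\zeta)
+(2\alpha/\zeta)K_\alpha(\zeta)$ gives
$|K_{\alpha+1}(\rho z)|\le(1+2\nu/|k|)|K_\alpha(\rho z)|$ for
$1/2\le\alpha\le\nu$. Starting from $\alpha=1/2$, we reach an order at least
$\nu$ in $\lfloor\nu\rfloor$ steps. This proves the lower bound for $b$. It
extends to real $k\ne0$ by continuity. For real $k$, the independence of
$\rho$ is understood for the flux $\im\La(\rho)\,|h(\rho)|^2$ of the fixed
solution $h$, as used in Section \ref{growth}. That flux is a constant
multiple of the Wronskian of $h$ and $\ol h$.
\end{proof}

\subsection{Unique continuation}
We need the three spheres inequality in the following form \cite{ARRV}. Let
$\cA=-\operatorname{div}(\mathbf a\na)$, where the matrix $\mathbf a$ is
real, symmetric, uniformly elliptic and Lipschitz. If $D_1,D_2,D_3$ are
concentric balls with strictly increasing radii, $W\in H^1(D_3)$ and
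$\cA W\in L^2(D_3)$, then
\begin{equation}\label{three}
\|W\|_{D_2}\le C\big(\|W\|_{D_1}+\|\cA W\|_{D_3}\big)^{\vartheta}
\big(\|W\|_{D_3}+\|\cA W\|_{D_3}\big)^{1-\vartheta}.
\end{equation}
Here the norms are $L^2$ norms. The constants $C$ and $\vartheta\in(0,1)$
depend only on the dimension, the radii, and the ellipticity and Lipschitz
constants.

\begin{lemma}\label{ucp}
Let $\cO\subset B_1$ be an obstacle. There is $C$ such that for all
$|\om|\le1/20$, all complex $\si$, and all $w\in H^1(B_4)$ vanishing on
$\cO$,
\[
\|w\|_{L^2(B_4)}\le e^{C\js}\big(\|P_\si w\|_{L^2(\Om\cap B_4)}
+\|w\|_{L^2(B_4\setminus B_3)}\big).
\]
\end{lemma}

\begin{proof}
As in \cite{LR}, we remove the parameter $\si$ by adding variables. We add
two of them, in order to keep the coefficients real. Let
\[
W(x,y)=e^{i\si y_1+\sqrt2\si y_2}w(x),\qquad
\cA=-\Delta_x-\Delta_y+\om^2\Theta^2+2\om\Theta\pa_{y_1},\qquad y\in\R^2 .
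\]
Then $\cA W=e^{i\si y_1+\sqrt2\si y_2}P_\si w$. The operator $\cA$ is in
divergence form. It is elliptic on $B_4\times\R^2$, uniformly in $\om$,
because $|\om||x|\le1/5$ there. Put
\begin{gather*}
Z=(\Om\cap B_4)\times(-2,2)^2,\qquad
Z_0=(B_4\setminus\ol B_3)\times(-2,2)^2,\\
N_1=\|W\|_Z+\|\cA W\|_Z,\qquad N_0=\|W\|_{Z_0}+\|\cA W\|_Z .
\end{gather*}
Since $Z$ is connected, we can apply \eqref{three} along finite chains of
balls starting in $Z_0$. For every compact $Z'\subset Z$ this gives
\begin{equation}\label{interp}
\|W\|_{Z'}\le CN_0^\vartheta N_1^{1-\vartheta},
\end{equation}
with $C$ and $\vartheta>0$ independent of $\om$ and $W$.

Near a point of $\pa\Om\times[-1,1]^2$ we use boundary normal coordinates for
the metric $\mathbf a^{-1}$. They depend smoothly on $\om$. In these
coordinates the coefficient matrix has no mixed normal-tangential entries.
Since $W$ vanishes on the boundary, its odd reflection solves an equation in
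divergence form whose coefficients are Lipschitz and elliptic, uniformly in
$\om$. We apply \eqref{three} to it, with $D_1$ lying over a fixed compact
subset of $Z$ and with $D_2$ containing a fixed neighborhood of the boundary
point. A finite covering then shows that \eqref{interp} holds for
$Z'=(\Om\cap B_3)\times(-1,1)^2$.

Let $n_0$ be the sum of the two norms on the right side in the statement, and
let $n_1=\|P_\si w\|_{L^2(\Om\cap B_4)}+\|w\|_{L^2(B_4)}\ge n_0$. The
exponential factor in $W$ has modulus between $e^{-5|\si|}$ and $e^{5|\si|}$
on $Z$. So \eqref{interp} gives
\[
n_1\le n_0+\|w\|_{L^2(B_3)}\le e^{C\js}n_0^\vartheta n_1^{1-\vartheta}.
\]
Hence $n_1\le e^{C\js/\vartheta}n_0$.
\end{proof}

\medskip
\noindent\textbf{Correction to Lemma \ref{bessel} (iv).} Its last sentence
should read: ``If $k$ is real then $\im\La(\rho)\,|h(\rho)|^2$ does not depend
on $\rho$.'' The factor $|h(\rho)|^2$ is necessary. The corrected statement is
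the one proved in Section \ref{tools} and used in Section \ref{growth}.

\end{document}
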